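\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{variant}[equation]{Variant}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shI}{\mathscr{I}}
\newcommand{\shK}{\mathscr{K}}
\newcommand{\shV}{\mathscr{V}}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{On the negativity of direct images of pluricanonical bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relative Fujita conjecture of Popa and Schnell fails even numerically. In every dimension $n\ge 4$, no twist $L^{\otimes l}$ with $l$ depending only on $n$ and $k$ makes the sheaves $f_*\omega_X^{\otimes k}$ nef. This happens already for finite covers of varieties of Picard number one. More generally, every coherent sheaf on $\PP^v$ is a quotient of such a direct image, on a base of dimension $2v+2$.
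\end{abstract}

\maketitle

\subsection{Introduction}

This paper asks whether the numerical part of Fujita's conjecture extends to direct images of pluricanonical bundles. We show that it does not, with any choice of constants.

\noindent
{\bf Fujita-type statements and nefness.}
We work over the complex numbers. The starting point is \cite[Conjecture 1.3]{PS}.

\begin{conjecture}[Popa--Schnell]\label{conj}
Suppose that $Y$ is a smooth projective $n$-fold with an ample line bundle $L$, and that $f\colon X\to Y$ is a morphism from a smooth projective variety. Then $f_*\omega_X^{\otimes k}\otimes L^{\otimes l}$ is globally generated whenever $k\ge 1$ and $l\ge k(n+1)$.
\end{conjecture}

Popa and Schnell proved this when $L$ is globally generated, and Ejiri \cite{Ejiri} gave bounds in terms of a globally generated power of $L$. For arbitrary $L$, generation on a dense open set, with bounds depending only on $n$ and $k$, is known by work of Dutta, Deng, Iwai and Dutta--Murayama \cite{Dutta,Deng,Iwai,DM}. When $f$ is the identity the statement is Fujita's freeness conjecture, a proof of which appears in the recent preprint \cite{OpenAI}.

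Fujita's conjecture has a much weaker numerical form, which follows from Mori's cone theorem: the line bundle $\omega_Y\otimes L^{\otimes n+1}$ is nef. In the same way, Conjecture \ref{conj} predicts that $f_*\omega_X^{\otimes k}\otimes L^{\otimes k(n+1)}$ is nef. This means that its pullback to a smooth projective curve never has a line bundle quotient of negative degree. Unlike global generation, nefness is unaffected by isolated base points, so one could hope for it even if the conjecture itself were false. Our main result rules this out.

\begin{theorem}\label{main}
Let $n\ge 4$, $k\ge 1$ and $l$ be integers. There is a finite surjective morphism $f\colon X\to Y$ of smooth projective $n$-folds, with $\Pic(Y)$ generated by an ample line bundle $L$, such that the vector bundle
\[
f_*\omega_X^{\otimes k}\otimes L^{\otimes l}
\]
is not nef. One can arrange that $f^*L$ is very ample, and that the bundle has a line bundle quotient of negative degree on a smooth rational curve $\Gamma$ with $L\cdot\Gamma=1$.
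\end{theorem}

It was known that the untwisted sheaf $f_*\omega_{X/Y}$ need not be nef; see Peternell--Sommese \cite{PeS} for finite covers, and Yun \cite{Yun} for examples and lower bounds in the normal crossing case. The point here is that negativity survives the twist by $\omega_Y^{\otimes k}$ and any prescribed power of $L$. In fact there is no restriction at all on the quotients supported on a linear subspace of small dimension.

\begin{variant}\label{universal}
Let $\shE$ be a coherent sheaf on $\PP^v$, with $v\ge 1$, and let $n\ge 2v+2$ and $k\ge 1$. There is a finite surjective morphism $f\colon X\to Y$ of smooth projective $n$-folds, an ample generator $L$ of $\Pic(Y)$, and an embedding $\PP^v\subset Y$ with $L|_{\PP^v}\simeq\shO(1)$, such that $\shE$ is a quotient of $f_*\omega_X^{\otimes k}$.
\end{variant}

Both statements come from the following explicit result, in which the cover does not depend on $k$.

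\begin{theorem}\label{technical}
Let $v\ge 1$, $n\ge 2v+2$ and $d\ge 2$. There is a smooth hypersurface
\[
Y\subset\PP(1^n,d,d+1)
\]
of degree $d(d+1)$, on which $L=\shO_Y(1)$ is an ample line bundle generating $\Pic(Y)$, together with a subvariety $\Lambda\simeq\PP^v$ with $L|_\Lambda\simeq\shO(1)$, and a finite surjective morphism $f\colon X\to Y$ from a smooth projective variety, such that:

\noindent
(i) The line bundle $f^*L$ is very ample.

\noindent
(ii) For every $k\ge 1$ there is a surjection
\[
f_*\omega_X^{\otimes k}\longrightarrow\bigoplus_{i=0}^{d-1}\shO_\Lambda\bigl(k(n-2v-3)-i\bigr).
\]
\end{theorem}

The proof has two parts. In \S2 we map $\PP^{v+1}$ to $Y$ so that a hypersurface of degree $d$ is folded $d$-to-$1$ onto $\Lambda$. The use of a very singular subvariety of small degree goes back to Miranda's examples of small Seshadri constants \cite[Example 5.2.1]{Lazarsfeld}. Here the singularities also vary along $\Lambda$, and this is what produces negative degrees. In \S3 we extend the map to a smooth finite cover of $Y$, in which $\PP^{v+1}$ has a normal bundle independent of $d$.

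\noindent
{\bf Applications.}
In \S4 we deduce that Conjecture \ref{conj} cannot be rescued by passing to symmetric or tensor powers. We also show that on these varieties the examples give the optimal twist for $k=1$, up to an additive constant depending only on $n$.

The results have clear limits. They concern special points of the base, and do not contradict the generic form of Conjecture \ref{conj}. They do not decide the numerical question for $n\le 3$, and they say nothing about Fujita's very ampleness conjecture.

\subsection{Pinched projective spaces in weighted hypersurfaces}

Throughout this section and the next we fix $v,n,d$ as in Theorem \ref{technical}, and set
\[
D=d(d+1),\qquad c=n-v-1.
\]
The hypothesis on $n$ says that $c\ge v+1$.

\noindent
{\bf The base.}
On $\PP(1^n,d,d+1)$ we use coordinates $x_0,\dots,x_v,u_0,\dots,u_{c-1}$ of weight $1$, a coordinate $y$ of weight $d$, and a coordinate $z$ of weight $d+1$. Put $g=x_0^d+\dots+x_v^d$. For constants $\gamma_0,\dots,\gamma_{c-1}$, consider the form of degree $D$
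\begin{equation}\label{equation}
G=z^d-y^d(y+g)+\sum_{i=0}^{v}u_ix_i^{D-1}+\sum_{i=0}^{c-1}\gamma_iu_i^D .
\end{equation}
Let $Y$ be the hypersurface it defines, and let $C_Y\subset\mathbb{A}^{n+2}\setminus\{0\}$ be the punctured affine cone over $Y$.

\begin{lemma}\label{base}
There are nonzero $\gamma_i$ for which $C_Y$ is smooth. For such a choice, $Y$ is a smooth projective $n$-fold, $L=\shO_Y(1)$ is an ample line bundle, and $\Pic(Y)=\mathbb{Z}\cdot L$.
\end{lemma}

\begin{proof}
Consider the linear system spanned by $F=z^d-y^d(y+g)$ and the monomials $u_ix_i^{D-1}$ and $u_i^D$ appearing in \eqref{equation}. After rescaling the equation and the $u_i$, a general member has the form \eqref{equation} with all $\gamma_i\ne0$. By Bertini's theorem its affine cone is smooth away from the base locus, which is given by $u=0$ and $F=0$.

Take a nonzero point of the base locus. If some $x_i\neq0$, then $\partial G/\partial u_i=x_i^{D-1}\ne0$. If all $x_i$ vanish, then $z^d=y^{d+1}$, so $z\ne0$ and $\partial G/\partial z\neq0$. Hence $C_Y$ is smooth.

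Since $d$ and $d+1$ are coprime, the only nonzero points with nontrivial stabilizer in $\mathbb{G}_m$ lie on the $y$-axis or the $z$-axis. The cone $C_Y$ misses both. It is therefore a $\mathbb{G}_m$-torsor over $Y$, so $Y$ is smooth and $\shO_Y(1)$ is an ample line bundle. Being an ample divisor, $Y$ is connected. The last assertion is Mori's Lefschetz theorem: on a weighted complete intersection of dimension at least $3$ avoiding the points with nontrivial stabilizer, $\shO(1)$ generates the Picard group \cite[Theorem 3.7]{Mori}.
\end{proof}

We fix such a $Y$. It contains the linear subspace
\[
\Lambda=\{u_0=\dots=u_{c-1}=y=z=0\}\simeq\PP^v,
\]
and $L|_\Lambda\simeq\shO(1)$.

\noindent
{\bf The pinching map.}
Let $W=\PP^{v+1}$, with coordinates $x_0,\dots,x_v,t$, and put $P=t^d-g$. Because of the identity $(tP)^d=P^d(P+g)$, the formula
\[
\nu(x,t)=(x,\ u=0,\ y=P,\ z=tP)
\]
takes values in $Y$. The forms $x_0,\dots,x_v,P$ have no common zero on $W$. Thus $\nu\colon W\to Y$ is a morphism, and $\nu^*L\simeq\shO_W(1)$.

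Let $V\subset W$ be the hypersurface $P=0$. The restriction of $\nu$ to $V$ is the projection $V\to\Lambda$ which forgets $t$. The homogeneous coordinate ring of $V$ is free over that of $\Lambda$, with basis $1,t,\dots,t^{d-1}$. It follows that for every integer $j$,
\begin{equation}\label{pushforward}
\nu_*\shO_V(j)\simeq\bigoplus_{i=0}^{d-1}\shO_\Lambda(j-i).
\end{equation}

\begin{remark}
Conjecture \ref{conj} does not require $f$ to be surjective, so $\nu$ is already a counterexample. For $v=1$, formula \eqref{pushforward} shows that $\nu_*\omega_{\PP^2}^{\otimes k}\otimes L^{\otimes l}$ has a quotient of degree $l-3k-d+1$ on the line $\Lambda$.
\end{remark}

\subsection{Extension to a finite cover}

We now put $W$ inside a smooth finite cover of $Y$. A general complete intersection containing $W$ would not do, since its canonical bundle would have large degree on $W$ and would cancel the negativity in \eqref{pushforward}. We use equations which have degree zero on $W$ instead.

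\begin{proposition}\label{cover}
There is a finite surjective morphism $f\colon X\to Y$ from a smooth projective variety, with $f^*L$ very ample, and an embedding $W\subset X$, such that
\[
f|_W=\nu\qquad\text{and}\qquad N_{W/X}\simeq\shO_W(-1)^{\oplus c}.
\]
\end{proposition}

\begin{proof}
{\em Step 1.} We set up the ambient space. The $v+2$ forms of degree $D$
\[
q_i=x_i^D\quad(0\le i\le v),\qquad q_{v+1}=(tP)^d
\]
have no common zero on $W$. They define an exact sequence of vector bundles
\[
0\longrightarrow\shK\longrightarrow\shO_W^{\oplus v+2}\longrightarrow\shO_W(D)\longrightarrow0,
\]
with $\shK$ of rank $v+1$. Fix $e\ge1$ such that $\shK(e)$ is globally generated, and such that every form in $x,t$ of degree at least $e$ belongs to the ideal $(q_0,\dots,q_{v+1})$.

Let $T\to W$ be the projective bundle of lines in $\shO_W(-1)^{\oplus c}\oplus\shO_W^{\oplus v+3}$. It has dimension $n+v+2$, and bihomogeneous coordinates of degrees
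\[
\deg x_i=\deg t=(1,0),\qquad \deg a_1=\dots=\deg a_c=(-1,1),
\]
\[
\deg s_0=\dots=\deg s_{v+2}=(0,1).
\]
Sections of $\shO_T(i,j)$ are polynomials of bidegree $(i,j)$. The bundle $\shO_T(0,1)$ is globally generated and very ample relative to $W$. Therefore
\[
M=\shO_T(1,e)
\]
is very ample. The subvariety
\[
Z=\{a_1=\dots=a_c=0\}=W\times\PP^{v+2}
\]
has normal bundle $\shO(-1,1)^{\oplus c}$. We write $\shI$ for its ideal sheaf and put $T^\circ=T\setminus Z$.

We will use the following observation. Let $\shF$ be a vector bundle on $W$ with $\shF(e)$ globally generated, and let $\shF(0,j)$ denote its pullback to $T$ twisted by $\shO_T(0,j)$. Then
\begin{equation}\label{generation}
H^0\bigl(T,\shI^e\cdot\shF(0,j)\bigr)\ \text{ generates }\ \shF(0,j)\ \text{ on }T^\circ,\ \text{ for all }j\ge e.
\end{equation}
Indeed, it suffices to take products of a section of $\shF(e)$, a monomial of degree $e$ in the $a_i$, and a section of $\shO_T(0,j-e)$.

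Finally, consider the vector bundle of rank $n+2$
\[
\shV=M^{\oplus n}\oplus M^{\otimes d}\oplus M^{\otimes d+1}.
\]
Substituting a section $\xi$ of $\shV$ for the variables $(x,u,y,z)$ gives a polynomial $G(\xi)$ of bidegree $(D,eD)$. We look for identities
\begin{equation}\label{identity}
G(\xi)=\sum_{i=0}^{v+1}q_i\Phi_i,\qquad \Phi_i\in H^0\bigl(T,\shO_T(0,eD)\bigr).
\end{equation}
The cover will be cut out by the $\Phi_i$, and mapped to $Y$ by $\xi$.

\noindent
{\em Step 2.} We find a solution of \eqref{identity} which behaves well along $Z$. In a projective space $\PP^{v+2}$ with coordinates $S,R_0,\dots,R_{v+1}$, consider the forms
\[
\Phi^0_i=R_iS^{D-1}+\gamma_iR_i^D\quad(0\le i\le v),\qquad \Phi^0_{v+1}=R_{v+1}^D-S^D .
\]
They have no common zero with $S=0$. For $S=1$ they are polynomials in separate variables, each with simple roots. So they define a reduced finite set, which contains the point $[1:0:\dots:0:1]$.

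Choose a finite morphism $\PP^{v+2}\to\PP^{v+2}$, given by forms of degree $e$, which is \'etale over this set. For instance, compose the $e$-th power map with a general linear automorphism. In this way $S$ and the $R_i$ become forms of degree $e$ in the variables $s_j$. The $\Phi_i^0$ then cut out a reduced finite set $\Sigma\subset\PP^{v+2}$ on which $S\neq0$. Fix a point $\sigma\in\Sigma$ lying over $[1:0:\dots:0:1]$.

Let $\xi^0\in H^0(T,\shV)$ be the section given by the substitution
\[
x_i\mapsto Sx_i,\qquad
u_i\mapsto\begin{cases}R_ix_i& i\le v,\\ 0& i>v,\end{cases}\qquad
y\mapsto S^dP,\qquad z\mapsto R_{v+1}^{d+1}\,tP .
\]
Since $P+g=t^d$, the form $z^d-y^d(y+g)$ becomes $(R_{v+1}^D-S^D)(tP)^d$. For $i\le v$, the form $u_ix_i^{D-1}+\gamma_iu_i^D$ becomes $x_i^D\Phi_i^0$. Therefore
\[
G(\xi^0)=\sum_{i=0}^{v+1}q_i\Phi_i^0 .
\]
The section $\xi^0$ has no zeros on $W\times\Sigma$, as one sees from its components $Sx_i$ and $S^dP$. On $W\times\{\sigma\}$ it defines the morphism $\nu$.

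\noindent
{\em Step 3.} We perturb this solution away from $Z$. Let $\Omega$ be the set of solutions $(\xi,\Phi)$ of \eqref{identity} with
\[
\xi\equiv\xi^0\quad\text{and}\quad\Phi\equiv\Phi^0\pmod{\shI^e}.
\]
Every $\xi\equiv\xi^0$ occurs in such a pair. To see this, expand $G(\xi)-G(\xi^0)$ in the variables $a$ and $s$. Each monomial that occurs has some degree $m\ge e$ in $a$, and its coefficient is a form of degree $D+m$ in $x,t$. By the choice of $e$, this coefficient is a combination of the $q_i$ with coefficients of degree $m$. Collecting terms gives the required $\Phi-\Phi^0$. It can be chosen to depend linearly on $G(\xi)-G(\xi^0)$, and it is unique up to a section of $\shI^e\cdot\shK(0,eD)$. Thus $\Omega$ is an affine space:
\[
\Omega\simeq H^0(T,\shI^e\cdot\shV)\times H^0\bigl(T,\shI^e\cdot\shK(0,eD)\bigr).
\]

Let $Q\to T^\circ$ be the space of pointwise solutions of \eqref{identity}. Its fiber over $p$ consists of the pairs $(\xi_p,\Phi_p)$ in the fiber of $\shV\oplus\shO_T(0,eD)^{\oplus v+2}$ which satisfy that equation. Since the $q_i$ have no common zero, $Q$ is an affine bundle of rank $v+1$ over the total space of $\shV|_{T^\circ}$. In particular it is smooth.

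By \eqref{generation}, the first factor of $\Omega$ surjects onto the fiber of $\shV$ at every $p\in T^\circ$, and the second surjects onto the fiber of $\shK(0,eD)$. It follows that the evaluation map
\[
\mathrm{ev}\colon\Omega\times T^\circ\longrightarrow Q
\]
has surjective differential everywhere, and so is smooth.

The subscheme of $Q$ defined by $\Phi_p=0$ is the bundle of affine cones $G(\xi_p)=0$. We split it into two parts.
\begin{itemize}
\item The open part where $\xi_p\ne0$ is a locally trivial bundle with fiber $C_Y$. By Lemma \ref{base} it is smooth, of codimension $1+(v+1)=v+2$ in $Q$.
\item The part where $\xi_p=0$ has codimension $(n+2)+(v+1)=\dim T+1$ in $Q$.
\end{itemize}
Pull both parts back by $\mathrm{ev}$ and project to $\Omega$. The second cannot dominate $\Omega$, for dimension reasons. To the first we apply generic smoothness. We conclude that for general $(\xi,\Phi)\in\Omega$, the scheme
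\[
X'=\{\Phi_0=\dots=\Phi_{v+1}=0\}\subset T
\]
is smooth of dimension $n$ at all of its points in $T^\circ$, and $\xi$ vanishes at none of them.

\noindent
{\em Step 4.} Along $Z$ the pair $(\xi,\Phi)$ agrees with $(\xi^0,\Phi^0)$. So $X'\cap Z=W\times\Sigma$ as schemes, and this is smooth of codimension $v+2$ in $Z$. The differentials of the $\Phi_i$ are therefore independent at these points, even after restriction to $Z$. Hence $X'$ is smooth of dimension $n$ there as well, and it meets $Z$ transversally. By Step 2, $\xi$ has no zeros on $X'\cap Z$.

Let $X$ be the connected component of $X'$ containing $W\times\{\sigma\}$, which we identify with $W$. On $X$ the section $\xi$ is nowhere zero, and $G(\xi)=0$ by \eqref{identity}. It thus defines a morphism
\[
f\colon X\to Y\qquad\text{with}\qquad f^*L\simeq M|_X .
\]
As $M$ is very ample, $f$ is finite. It is surjective because $\dim X=\dim Y$. We saw in Step 2 that $f|_W=\nu$, and transversality gives
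\[
N_{W/X}\simeq N_{Z/T}|_W\simeq\shO_W(-1)^{\oplus c}. \qedhere
\]
\end{proof}

The statements in the Introduction now follow quickly.

\begin{proof}[Proof of Theorem \ref{technical}]
Take $Y$ from Lemma \ref{base} and $f$ from Proposition \ref{cover}. Only (ii) remains to be proved. By adjunction,
\[
\omega_X|_W\simeq\omega_W\otimes(\det N_{W/X})^{-1}\simeq\shO_W(c-v-2)=\shO_W(n-2v-3).
\]
Restriction to $V\subset W$ therefore gives a surjection
\[
\omega_X^{\otimes k}\longrightarrow\shO_V\bigl(k(n-2v-3)\bigr).
\]
Since $f$ is finite, it stays surjective after applying $f_*$. As $f|_V=\nu|_V$, the direct image of the target is computed by \eqref{pushforward}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{technical} with $v=1$ and $\Gamma=\Lambda$. A finite surjective morphism of smooth varieties is flat, so $f_*\omega_X^{\otimes k}$ is a vector bundle. The last summand in (ii) gives a quotient of $f_*\omega_X^{\otimes k}\otimes L^{\otimes l}$ on $\Gamma$ of degree
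\[
l+k(n-5)-d+1 .
\]
This is negative for $d$ large.
\end{proof}

\begin{proof}[Proof of Variant \ref{universal}]
Put $j=k(n-2v-3)$. Suppose that $\shE'\subset\shE$ is a proper coherent subsheaf. For all large $i$ the sheaf $\shE(i-j)$ is globally generated, so there is a morphism $\shO(j-i)\to\shE$ whose image is not contained in $\shE'$. Start with $\shE'=0$ and repeat, enlarging $\shE'$ and increasing $i$ each time. By the Noetherian property, this ends with a surjection
\[
\bigoplus_{i=0}^{d-1}\shO(j-i)\longrightarrow\shE
\]
for some $d\ge2$. Compose it with the surjection of Theorem \ref{technical}.
\end{proof}

\subsection{Asymptotic generation, and the size of the necessary twist}

Weak positivity is formulated in terms of high symmetric powers, twisted by an auxiliary line bundle. The examples show that this extra freedom does not restore a uniform bound at every point.

\begin{corollary}\label{powers}
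Given $n\ge4$, $k\ge1$ and $l$, let $f$, $L$ and $\Gamma$ be as in Theorem \ref{main}, and put $\shF=f_*\omega_X^{\otimes k}\otimes L^{\otimes l}$. Then for every line bundle $A$ on $Y$ and all sufficiently large $m$, the sheaves
\[
S^m\shF\otimes A\qquad\text{and}\qquad\shF^{\otimes m}\otimes A
\]
are not generated by global sections at any point of $\Gamma$.
\end{corollary}

\begin{proof}
Both surject onto a line bundle on $\Gamma$ of degree at most $A\cdot\Gamma-m$. For large $m$ this line bundle has no nonzero sections.
\end{proof}

\begin{remark}
If one gives up Picard number one, this failure occurs in codimension three for every $n\ge4$. Take the product of a four-dimensional example with $\PP^{n-4}$, polarized by $L\boxtimes\shO(1)$. The conclusion of Corollary \ref{powers} then holds along $\Gamma\times\PP^{n-4}$.
\end{remark}

\noindent
{\bf An upper bound.}
For $k=1$, the cover in Theorem \ref{technical} with $v=1$ needs a twist $l\ge d-n+4$ in order to become nef. No morphism to $Y$ is much worse. This follows from the usual Koszul argument and Koll\'ar's vanishing theorem \cite[Theorem 2.1]{Kollar}. The latter says that $R^ih_*\omega_{X}\otimes A$ has no higher cohomology, for any morphism $h\colon X\to Y$ from a smooth projective variety and any ample line bundle $A$ on $Y$.

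\begin{proposition}
Let $(Y,L)$ be as in Lemma \ref{base}, and let $h\colon X\to Y$ be any morphism from a smooth projective variety. Then $R^ih_*\omega_X\otimes L^{\otimes l}$ is globally generated for all $i$ and all $l\ge d+n$.
\end{proposition}

\begin{proof}
Fix $p\in Y$. We first find $n$ forms vanishing at $p$, of total degree at most $n-1+d$, whose common zero locus in $Y$ is finite. If all coordinates of weight $1$ vanish at $p$, take these $n$ coordinates. Otherwise, choose a linear form $w$ with $w(p)\neq0$, and take $n-1$ independent linear forms vanishing at $p$, together with $y-\lambda w^d$ for the appropriate constant $\lambda$. In both cases the zero locus is finite, because $G$ is monic in $z$.

Let $\mathscr{J}$ be the ideal sheaf generated by these forms, and put $\shF=R^ih_*\omega_X\otimes L^{\otimes l}$. Tensoring their Koszul complex with $\shF$ gives a complex that surjects onto $\mathscr{J}\cdot\shF$ and is exact away from a finite set. Its terms are sums of sheaves $R^ih_*\omega_X\otimes L^{\otimes m}$ with $m\ge1$, so they have no higher cohomology. Chasing through the complex, as in \cite[Proposition B.1.2]{Lazarsfeld}, gives $H^1(Y,\mathscr{J}\cdot\shF)=0$. Thus $H^0(Y,\shF)$ surjects onto the sections of the finite length sheaf $\shF/\mathscr{J}\shF$, and hence onto the fiber of $\shF$ at $p$.
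\end{proof}

The condition $n\ge 2v+2$ enters through the terms $u_ix_i^{D-1}$ in \eqref{equation}, which make $Y$ smooth along $\Lambda$. One needs $v+1$ of them, so the construction does not reach threefolds.

\begin{question}
Is there a constant $l(k)$ such that $f_*\omega_X^{\otimes k}\otimes L^{\otimes l(k)}$ is nef for every morphism from a smooth projective variety to a smooth projective threefold with an ample line bundle $L$?
\end{question}

\begin{thebibliography}{Laz04}

\bibitem[Den21]{Deng} Y.~Deng, \emph{Applications of the Ohsawa--Takegoshi extension theorem to direct image problems}, Int. Math. Res. Not. (2021).

\bibitem[Dut17]{Dutta} Y.~Dutta, \emph{On the effective freeness of the direct images of pluricanonical bundles}, arXiv:1701.08830.

\bibitem[DM17]{DM} Y.~Dutta and T.~Murayama, \emph{Effective generation and twisted weak positivity of direct images}, arXiv:1712.08723.

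\bibitem[Eji22]{Ejiri} S.~Ejiri, \emph{Notes on direct images of pluricanonical bundles}, arXiv:2210.05157.

\bibitem[Iwa17]{Iwai} M.~Iwai, \emph{On the global generation of direct images of pluri-adjoint line bundles}, arXiv:1712.06293.

\bibitem[Kol86]{Kollar} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem[Laz04]{Lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Mor75]{Mori} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[PeS99]{PeS} T.~Peternell and A.~J.~Sommese, \emph{Ample vector bundles and branched coverings}, arXiv:math/9907081.

\bibitem[PS14]{PS} M.~Popa and C.~Schnell, \emph{On direct images of pluricanonical bundles}, arXiv:1405.6125.

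\bibitem[Yun25]{Yun} Z.~Yun, \emph{On nefness of the lowest piece of Hodge modules}, arXiv:2507.01731.

\end{thebibliography}

\end{document}
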